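# Positive expansions of characters and Hodge numbers of configuration spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lusztig's theorem on Kostka–Foulkes polynomials, and the theorem of Grojnowski and Haiman on LLT polynomials, say that multiplication by an irreducible character is positive in certain $t$-deformed bases. We define a $t$-analogue of the character of each parabolic Verma module with real highest weight, over any symmetrizable Kac–Moody algebra. We prove that the product of any two of these expands with coefficients in $\mathbb N[t]$. This gives positive $t$-analogues of tensor product and Levi branching multiplicities in all symmetrizable types. In particular, an irreducible character times a Hall–Littlewood function is Hall–Littlewood positive. It also gives a positivity theorem for products of two nonsymmetric Hall–Littlewood functions, which appears to be new even in type $A$. All the coefficients are identified with Hodge numbers of local systems on configuration spaces.

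## 1. Introduction

This paper grows out of the positivity of the Kostka–Foulkes polynomials $K_{\lambda,\mu}(t)$, which are the coefficients of an irreducible character $\chi_\lambda$ in the Hall–Littlewood basis $P_\mu$. Lecouvey and Lenart [LL] refine this positivity by looking for other bases in which characters expand positively. Their basis is that of the layer sums, and they also treat the limiting series $\prod_{\alpha>0}(1-te^{-\alpha})^{-1}$ attached to the crystal $B(\infty)$. We place this series and the characters $\chi_\lambda$ in a single family, and we prove that all products within the family expand positively.

In finite type, the following polynomials are known to have nonnegative coefficients:

- the $K_{\lambda,\mu}(t)$, by Lusztig [Lu1];
- the $t$-analogues of Littlewood–Richardson coefficients which form the Schur expansions of LLT polynomials [LT, GH];
- their generalizations to all finite root systems, by Grojnowski and Haiman [GH], which include the coefficients of $\chi_\lambda$ times a nonsymmetric Hall–Littlewood polynomial.

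For recent work in these directions, see [CKL, DJL, PS]. Nearby statements fail: products of Demazure characters need not be atom positive [Ho], and Demazure characters need not be positive in $t$-atoms [Al].

The proofs of the three general results above use Kazhdan–Lusztig theory for the affine Weyl group. For a Kac–Moody algebra, the corresponding group is not a Coxeter group. Viswanath [Vi] defined $P_\mu$ and $K_{\lambda,\mu}(t)$ in this setting, and Slofstra [Sl] proved the positivity of $K_{\lambda,\mu}(t)$ in affine type at positive level, using Lie algebra cohomology.

In Section 2 we define a $t$-analogue $M^J_\Lambda$ of the character of the parabolic Verma module with Levi subset $J$ and highest weight $\Lambda$. If $J$ is the set of all simple roots, it is $\chi_\Lambda$. Our main result, Theorem 2.8, is
$$M^J_\Lambda\,M^{J'}_{\Lambda'}=\sum_\Omega N_\Omega(t)\,M^{J\cap J'}_\Omega,\qquad N_\Omega(t)\in\mathbb N[t].$$
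The LLT situation is the one in which a factor is an irreducible character.

The proof has two ingredients. The first, in Section 3, consists of the local systems of Schechtman and Varchenko [SV] on spaces of colored points in $\mathbb C$. The stalks of their intersection complexes are known from [BFS, KS], and their resonances are the Kac–Kazhdan equations [STV].

The second ingredient, in Section 4, is a formula for the Hodge polynomials of these complexes when the monodromy is close to $1$. (A formula for the Hodge numbers of closely related spaces is asked for in [BBM].) As in [BS], we use Deligne extensions on a normal crossing compactification. We then sum over trees, following Getzler [Ge].

In Section 5 we determine the Hodge types of the stalks and identify $N_\Omega(t)$ with the Hodge polynomial of a single cohomology group. No Kazhdan–Lusztig theory is used.

Section 6 contains the applications. We do not obtain a charge statistic for $N_\Omega(t)$. We show that every Kronecker coefficient is a coefficient of some $N_\Omega(t)$, so a statistic valid in our generality would also solve the Kronecker problem.

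## 2. The $t$-characters: notation, definitions, and first properties

### 2.1. Characters and deformed denominators

Let $\mathfrak g$ be a symmetrizable Kac–Moody algebra [Kac], with simple roots $\alpha_i$ ($i\in I$), root multiplicities $m_\alpha$, and Weyl group $W$. All weights are real. We normalize the invariant form so that $(\alpha_i,\alpha_i)\in2\mathbb Z_{>0}$, and we write $|a|^2=(a,a)$, a number which may be negative. Fix $\rho$ with $\langle\rho,\alpha_i^\vee\rangle=1$ for all $i$.

For $J\subseteq I$, let $Q_J^+=\sum_{j\in J}\mathbb N\alpha_j$, and put $Q^+=Q_I^+$. We write $b\le a$ if $a-b\in Q^+$. A weight $\Lambda$ is *$J$-dominant* if $\langle\Lambda,\alpha_j^\vee\rangle\in\mathbb N$ for all $j\in J$, and *dominant* if it is $I$-dominant. For dominant $\lambda$, let $V(\lambda)$ be the irreducible module and $\chi_\lambda$ its character.

A *series* is a sum $f=\sum f_be^b$ with $f_b\in\mathbb Z[t]$, supported in some $a-Q^+$. We also write $f_b=[e^b]f$. It is *monic with top $a$* if $f_a=1$. Two such series agree *to depth $\beta$* if their coefficients at $a-\gamma$ agree for $0\le\gamma\le\beta$. Set
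$$\Delta_t=\prod_{\alpha>0}(1-te^{-\alpha})^{m_\alpha},\qquad \Delta=\Delta_1,\qquad Z=\Delta_t/\Delta,\qquad A_J(a)=\sum_{w\in W_J}(-1)^{\ell(w)}e^{wa}.$$
For dominant $\lambda$ and $\mu$, the Kostka–Foulkes polynomial is $K_{\lambda,\mu}(t)=[e^\mu](\chi_\lambda/Z)$. Finally, put
$$c_a(\gamma)=\tfrac12\big(|a-\gamma|^2-|a|^2\big)=\tfrac12(\gamma,\gamma)-(a,\gamma),\qquad c=c_\rho .$$

We need two inequalities. The first is Kostant's.

**Lemma 2.1.**

1. *If $\lambda$ is dominant, then $e^\rho\Delta_t\chi_\lambda$ is supported on $|b|^2\le|\lambda+\rho|^2$.*
2. *If $c(\gamma)\ge0$, then $[e^{-\gamma}]\Delta_t$ equals $(-t)^{\ell(w)}$ when $\gamma=\rho-w\rho$, and vanishes when $\gamma\notin\rho-W\rho$.*

*Proof.* The support in (1) is contained in that of the $W$-invariant series $e^\rho\Delta_{-1}\chi_\lambda$. Each weight of the latter is conjugate to a dominant weight $b=\lambda+\rho-\gamma$ with $\gamma\in Q^+$. The difference $|\lambda+\rho|^2-|b|^2=(\lambda+\rho+b,\gamma)$ is positive unless $\gamma=0$.

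For $\lambda=0$, the weight $w\rho$ occurs once. It comes from the $\ell(w)$ positive roots made negative by $w^{-1}$. This gives (2). ∎

**Lemma 2.2.** *Let $0\le\gamma\le\beta=\lambda-\mu$. Assume that $(\lambda,\alpha_i)\ge0$ and $(\mu,\alpha_i)\ge0$ for all $i$ in the support of $\gamma$. Then $(\gamma,\gamma+\mu)\ge0$. If equality holds and $\gamma\neq0$, then $\lambda$ is orthogonal to a connected component of the support of $\beta$.*

*Proof.* Write $\beta=\sum\beta_i\alpha_i$ and $\gamma=\sum r_i\beta_i\alpha_i$, with $0\le r_i\le1$. An identity familiar from Kac's work on quivers, checked by expanding, reads
$$(\gamma,\gamma+\mu)=\sum_i r_i\beta_i\big(\alpha_i,\,r_i\lambda+(1-r_i)\mu\big)-\sum_{i<j}(\alpha_i,\alpha_j)\beta_i\beta_j(r_i-r_j)^2 .$$
Every term contributes nonnegatively. In case of equality, $r$ is constant on each component, and $\lambda$ is orthogonal to each component on which $r>0$. ∎

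### 2.2. The definition of the $t$-characters

**Lemma 2.3.** *Let $u$ be a series supported on $|b|^2=R$. There is a unique series $X(u)$ such that $X(u)-u$ is supported on $|b|^2>R$ and $ZX(u)$ is supported on $|b|^2\le R$.*

*Proof.* We determine the coefficients from the top down. If $|b|^2\le R$, the coefficient of $X(u)$ at $b$ is prescribed. Otherwise it is determined by $[e^b]ZX(u)=0$, since $Z$ is monic with top $0$. A maximal weight of the difference of two solutions would satisfy both inequalities, so the solution is unique. ∎

If $u$ is monic with top $a$, this recursion shows that, to depth $\beta$, the series $e^{-a}X(u)$ depends only on $e^{-a}u$ and on the set of $\gamma\le\beta$ with $c_a(\gamma)>0$.

**Definition 2.4.** For a $J$-dominant weight $\Lambda$, the *$t$-character* $M^J_\Lambda$ is defined by
$$e^\rho\Delta\,M^J_\Lambda=X\big(A_J(\Lambda+\rho)\big).$$
We write $M_\Lambda=M^\emptyset_\Lambda$. For any weight $a$, we put $E_a=ZX(e^a)=e^\rho\Delta_tM_{a-\rho}$.

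**Proposition 2.5.** *The series $M^J_\Lambda$ is monic with top $\Lambda$ and is $W_J$-invariant. At $t=1$ it is the character of the parabolic Verma module. For dominant $\lambda$, we have $M^I_\lambda=\chi_\lambda$.*

*Proof.* Monicity is clear. At $t=1$ we have $Z=1$, so $X(u)=u$. The last assertion follows from the Weyl–Kac formula and Lemma 2.1(1).

For invariance, put $a=\Lambda+\rho$. Let $B$ be the set of $b\le a$ such that $b-\rho$ is $J$-dominant and $|b|^2>|a|^2$. By triangularity, there is a series
$$X=A_J(a)+\sum_{b\in B}k_bA_J(b)$$
with $[e^b]ZX=0$ for all $b\in B$. It is $W_J$-antiinvariant, so it suffices to show that $X=X(A_J(a))$.

If this fails, choose a maximal $b$ in the support of $ZX$ with $|b|^2>|a|^2$. Since $b\notin B$, we have $\langle b,\alpha_j^\vee\rangle\le0$ for some $j\in J$. Let $Z_j$ be the product of the factors of $Z$ with $\alpha\ne\alpha_j$, which is $s_j$-invariant. Then
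$$ZX=(1-te^{-\alpha_j})G,\qquad G=Z_jX/(1-e^{-\alpha_j}).$$
On the $\alpha_j$-string through $b$, the series $G$ is a finite combination of sums $e^d+e^{d-\alpha_j}+\dots+e^{s_jd+\alpha_j}$ with $\langle d,\alpha_j^\vee\rangle\ge1$. Take the largest $d$ which occurs. On this string, $ZX$ is supported between $s_jd$ and $d$, and its coefficient at $d$ is nonzero. Hence $d>b$ and $|d|^2\ge|b|^2$, which contradicts maximality. ∎

The recursion of Lemma 2.3, with ties broken the other way, defines a unique monic series $Y_b$ with top $-b$ such that

- $Y_b$ is supported on $|d|^2\ge|b|^2$, and
- $ZY_b-e^{-b}$ is supported on $|d|^2<|b|^2$.

**Proposition 2.6.** *Let $f$ be a $W_J$-invariant monic series with $J$-dominant top $\Theta$. Then $f$ has a unique expansion $\sum n_\Omega M^J_\Omega$ over $J$-dominant $\Omega\le\Theta$. With $b=\Omega+\rho$, we have*
$$n_\Omega=[e^0]\big(e^\rho\Delta_t\,f\,Y_b\big).\tag{2.1}$$
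*If $(\gamma,\gamma+2b)\ge0$ for all $0\le\gamma\le\Theta-\Omega$, then $n_\Omega=[e^b](e^\rho\Delta f)$.*

*Proof.* The maximal weights of $f$ are $J$-dominant, so Proposition 2.5 gives the expansion by successive subtraction.

It suffices to check (2.1) for $f=M^J_\Lambda$. Put $a=\Lambda+\rho$ and $X=X(A_J(a))$. We compute the constant term of $ZXY_b$ in two ways.

If $|a|^2<|b|^2$, the grouping $(ZX)\cdot Y_b$ gives $0$. If $|a|^2\ge|b|^2$, the grouping $X\cdot(ZY_b)$ gives $[e^b]A_J(a)=\delta_{a,b}$.

Under the last hypothesis, $ZY_b=e^{-b}$ to depth $\Theta-\Omega$. ∎

**Example 2.7.** For $\mathfrak{sl}_2$, put $n=\max(0,\lfloor\langle\Lambda+\rho,\alpha^\vee\rangle\rfloor)$. Then
$$M_\Lambda=\sum_{k\ge0}t^{\max(0,k-n)}e^{\Lambda-k\alpha}.$$
For any $\mathfrak g$ and any fixed depth, $M_\Lambda=e^\Lambda/\Delta$ when all $\langle\Lambda,\alpha_i^\vee\rangle\gg0$. Similarly, $M_\Lambda=e^\Lambda/\Delta_t$ when all $\langle\Lambda,\alpha_i^\vee\rangle\ll0$. The latter is the $t$-character of $B(\infty)$ in [LL].

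### 2.3. The main theorem

**Theorem 2.8.** *Let $\Lambda$ be $J$-dominant and let $\Lambda'$ be $J'$-dominant. In the expansion*
$$M^J_\Lambda\,M^{J'}_{\Lambda'}=\sum_\Omega N_\Omega(t)\,M^{J\cap J'}_\Omega,$$
*every $N_\Omega(t)$ lies in $\mathbb N[t]$.*

**Remarks 2.9.** (1) In finite type and for integral $a$, the conditions defining $E_a$ are the triangularity and orthogonality of the nonsymmetric Hall–Littlewood polynomials. We use the same name in general. No proof below depends on this identification.

(2) Such polynomials are known to govern signatures of invariant forms on Verma modules [Ye], and signatures are related to Hodge filtrations [DV]. These facts suggested Definition 2.4.

## 3. Intersection complexes on configuration spaces

### 3.1. Conventions

Fix $\beta\in Q^+$. Throughout Sections 3–5, series are considered to depth $\beta$, and we allow coefficients in $\mathbb Z[t^{\pm1}]$.

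Fix distinct points $z_1,\dots,z_k\in\mathbb C$, where $k\ge0$, and weights $\Lambda_1,\dots,\Lambda_k$ with all $(\Lambda_j,\alpha_i)$ rational. Put
$$\Lambda_\infty=\beta-2\rho-\sum_{j=1}^k\Lambda_j,\qquad c_j=c_{\Lambda_j+\rho}\quad(j=1,\dots,k,\infty).$$
Choose an even integer $p>0$ such that all $p(\Lambda_j,\alpha_i)$ are even integers. Then choose a large integer $m$, and put $\theta=p/m$. Only finitely many largeness conditions will be imposed. In particular, we require $\theta|c(\gamma)|<1$ and $\theta|c_j(\gamma)|<1$ for $0\le\gamma\le\beta$.

Let $\mathcal K$ be the local system on $\mathbb C^*$ of flat sections of $d+\frac1m\,d\log z$. It has finite monodromy, so it is a polarized variation of Hodge structure of type $(0,0)$. The sheaves below therefore underlie mixed Hodge modules with cyclotomic coefficients [Sa]. Restriction, external products, intermediate extension and cohomology are taken in this category. Permutations of tensor factors obey the Koszul sign rule [MSS].

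For a cohomologically graded space $H$ with Hodge filtration $F$, put
$$h(H)=\sum_{n,s}(-1)^n\dim(\operatorname{gr}_F^sH^n)\,t^s .$$
For instance, $h(H_c^*(\mathbb C))=t$ and $h(H^*(\mathbb C^*))=1-t$.

### 3.2. The sheaves

For $\gamma=\sum\gamma_i\alpha_i\in Q^+$, take a set $S_\gamma$ with $\gamma_i$ elements of color $i$. Write $\alpha(r)$ for the simple root which colors $r$. The *charge* of a subset is the sum of its colors. Let $\Sigma_\gamma$ be the group of color-preserving permutations. On $\mathbb C^{S_\gamma}$, consider the $\Sigma_\gamma$-invariant rational functions
$$\Phi_\gamma=\prod_{r<s}(x_r-x_s)^{p(\alpha(r),\alpha(s))},\qquad \Psi_{\gamma,j}=\prod_r(x_r-z_j)^{-p(\Lambda_j,\alpha(r))}.$$

For a product $\Phi$ of $\Phi_\gamma$ with some of the $\Psi_{\gamma,j}$, let $\mathcal P(\Phi)$ be the intermediate extension to $\mathbb C^{S_\gamma}$ of $\Phi^*\mathcal K[\,|S_\gamma|\,]$. We regard the shift as a tensor product of one copy of $\mathbb C[1]$ for each point. Thus the natural action of $\Sigma_\gamma$ is twisted by the sign character.

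Define three graded spaces, taking $\Sigma$-invariants in each case:

- $U_\gamma$ is the stalk cohomology of $\mathcal P(\Phi_\gamma)$ at the origin;
- $U^j_\gamma$ is the stalk cohomology of $\mathcal P(\Phi_\gamma\Psi_{\gamma,j})$ at $(z_j,\dots,z_j)$;
- $H_\beta$ is $H_c^*(\mathbb C^{S_\beta},\mathcal P)$, where $\mathcal P=\mathcal P(\Phi_\beta\prod_{j\le k}\Psi_{\beta,j})$.

Put
$$u=\sum_\gamma h(U_\gamma)e^{-\gamma},\qquad u_j=\sum_\gamma h(U^j_\gamma)e^{-\gamma},\qquad u_\infty=1.$$

**Lemma 3.1.**

1. *If $c(\gamma)\ne0$, then $U_\gamma=0$. If $c_j(\gamma)\ne0$, then $U^j_\gamma=0$.*
2. *If $c_\infty(\gamma)\neq0$ for all $0<\gamma\le\beta$, then $H_\beta$ is concentrated in degree $0$.*

*Proof.* (1) Translate $z_j$ to $0$. The functions $\Phi_\gamma$ and $\Phi_\gamma\Psi_{\gamma,j}$ are homogeneous, of degrees $pc(\gamma)$ and $pc_j(\gamma)$.

If $\Phi$ has degree $d$, the pullback of $\mathcal P(\Phi)$ under the scaling action of $\mathbb C^*$ is $\mathcal K^{\otimes d}\boxtimes\mathcal P(\Phi)$. Its restriction to $\mathbb C^*\times\{0\}$ is constant. Hence the stalk at $0$ vanishes when $0<|d|<m$.

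(2) Let $\iota:\mathbb C^{S_\beta}\to(\mathbb P^1)^{S_\beta}$ be the inclusion. Consider a point at which a subset of charge $\gamma\neq0$ lies at infinity, and use the coordinates $y_r=1/x_r$ for this subset. The exponent of $y_r$ in the function defining $\mathcal P$ is
$$-p\Big(\alpha(r),\,\beta-\alpha(r)-\sum_{j\le k}\Lambda_j\Big)=-p(\alpha(r),\Lambda_\infty).$$
Up to a unit, that function is therefore a homogeneous function of the $y_r$ of degree $pc_\infty(\gamma)$, times a function of the other coordinates. The argument of (1) shows that the stalk of $R\iota_*\mathcal P$ vanishes at our point.

Thus $H_c^*(\mathbb C^{S_\beta},\mathcal P)=H^*(\mathbb C^{S_\beta},\mathcal P)$. By Artin's vanishing theorem, the left side vanishes in negative degrees and the right side in positive degrees. ∎

### 3.3. The dimensions of the stalks

Let $\mathfrak B_v$ be the Nichols algebra with diagonal braiding $v^{(\alpha_i,\alpha_j)}$. We use the following theorem of Kapranov and Schechtman [KS, §3.3, Theorem 3.3.1 and Corollary 3.3.5], which extends results of [BFS]:

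> The stalk at the origin of the intersection complex attached to a braided vector space, with each point placed in degree $-1$, is the bar complex of its Nichols algebra.

Intermediate extension commutes with direct image under the finite quotient by $\Sigma_\gamma$. In our case the theorem therefore says that
$$(U_\gamma)^{-n}\cong\operatorname{Tor}^{\mathfrak B_v}_n(\mathbb C,\mathbb C)_\gamma,\qquad v=e^{\pm\pi\sqrt{-1}\,\theta}.$$
The sign depends on an orientation convention and plays no role.

**Proposition 3.2.** *For large $m$, the space $U_\gamma$ is one-dimensional, of parity $\ell(w)$, if $\gamma=\rho-w\rho$. It is zero otherwise. The same holds with $\mathcal K$ replaced by its dual.*

*Proof.* In a fixed degree and for all but finitely many $v$, these Tor groups have the same dimensions as for generic $v$. For generic $v$, the algebra $\mathfrak B_v$ is Lusztig's algebra $\mathbf f$.

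The $\mathbb Q[v]_{(v-1)}$-subalgebra of $\mathbf f$ generated by the Chevalley generators is free of finite rank in each degree. Its fiber at $v=1$ satisfies the Serre relations, so it is a quotient of $U(\mathfrak n)$, where $\mathfrak n=\bigoplus_{\alpha>0}\mathfrak g_\alpha$. The two have the same graded dimension [Lu2, §33.1], so they are equal.

Semicontinuity for the bar complex now gives $\dim\operatorname{Tor}_n^{\mathbf f}\le\dim H_n(\mathfrak n)$ in degree $\gamma$, with equal Euler characteristics. By [GL], $H_n(\mathfrak n)$ has one basis vector of degree $\rho-w\rho$ for each $w$ of length $n$. The assertion follows. ∎

## 4. A formula for the Hodge polynomial

A monic series with top $0$ can be written uniquely as $f=\prod_{n,\gamma}(1-t^ne^{-\gamma})^{k_{n,\gamma}}$. Put
$$f^{[t^s]}=\prod_{n,\gamma}(1-t^{n+s}e^{-\gamma})^{k_{n,\gamma}},$$
and extend this to exponents in $\mathbb Z[t]$ by $f^{[g+g']}=f^{[g]}f^{[g']}$. For example, $\Delta^{[t]}=\Delta_t$ and $\Delta^{[t-1]}=Z$.

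Define monic series $\hat u$ and $\hat u_j$ ($j=1,\dots,k,\infty$) by the conditions
$$[e^{-\gamma}](\hat u-u)=0\ \text{ if }c(\gamma)\le0,\qquad [e^{-\gamma}]\,\hat u^{[t]}=0\ \text{ if }c(\gamma)>0,\tag{4.1}$$
$$[e^{-\gamma}](\hat u_j-u_j)=0\ \text{ if }c_j(\gamma)\le0,\qquad [e^{-\gamma}]\,\hat u^{[t-1]}\hat u_j=0\ \text{ if }c_j(\gamma)>0.\tag{4.2}$$
These determine the series by induction on $\gamma$. For (4.1), note that $[e^{-\gamma}]\hat u^{[t]}$ equals $t\,[e^{-\gamma}]\hat u$ plus terms which depend only on smaller degrees.

**Theorem 4.1.** *We have*
$$h(H_\beta)=[e^{-\beta}]\;\hat u^{[t-k]}\,\hat u_1\cdots\hat u_k\,\hat u_\infty .$$

*Proof.* Put $C=\mathbb C\setminus\{z_1,\dots,z_k\}$. Let $\operatorname{Conf}_nC$ be the space of $n$ ordered distinct points of $C$.

**Step 1: reduction to local systems.** Stratify $\mathbb C^{S_\beta}$ by the pattern of coincidences. On a stratum, a subset of charge $\delta_j$ lies at $z_j$. The remaining points form blocks of charges $\gamma_1,\dots,\gamma_n$, placed at distinct points $x_1,\dots,x_n$ of $C$.

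Near the stratum, the function defining $\mathcal P$ is a unit times $\prod_r\Phi_{\gamma_r}\prod_j\Phi_{\delta_j}\Psi_{\delta_j,j}$. Up to a constant, the unit restricts to
$$\phi=\prod_{r<s}(x_r-x_s)^{p(\gamma_r,\gamma_s)}\prod_{r,j}(x_r-z_j)^{p(\gamma_r,\,\delta_j-\Lambda_j)} .$$
Intermediate extension commutes with external products, and each $\Phi_{\gamma_r}$ is translation invariant. Hence the cohomology of $\mathcal P$ along the stratum is $\phi^*\mathcal K$ tensored with the stalks of the factors. Summing over strata and taking invariants, we obtain
$$h(H_\beta)=\sum_n h\Bigg(\Big[\bigoplus H_c^*(\operatorname{Conf}_nC,\phi^*\mathcal K)\otimes\bigotimes_rU_{\gamma_r}\otimes\bigotimes_jU^j_{\delta_j}\Big]^{\mathfrak S_n}\Bigg).\tag{4.3}$$
The direct sum is over $\gamma_r>0$ and $\delta_j\ge0$ with total $\beta$. By Lemma 3.1(1), we may assume that $c(\gamma_r)=0$ and $c_j(\delta_j)=0$. Put $\delta_\infty=0$.

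**Step 2: compactification.** Let $\overline C_n$ be the Fulton–MacPherson compactification [FM] of $\operatorname{Conf}_nC$, relative to the marked points $z_1,\dots,z_k,\infty$ of $\mathbb P^1$. It is smooth and projective, and its boundary $D$ has simple normal crossings. The components of $D$ are of two kinds:

- $D_A$, with $|A|\ge2$, where the points indexed by $A$ collide;
- $D_{A,j}$, with $A\neq\emptyset$, where they tend to the $j$-th marked point.

A set $T$ of components has nonempty intersection $D_T$ exactly when it is nested. The corresponding open stratum $D_T^\circ$ is the product of:

- a configuration space of $C$;
- one factor $\operatorname{Conf}_s\mathbb C/\mathrm{Aff}$, with $s\ge2$, for each $D_A\in T$;
- one factor $\operatorname{Conf}_s\mathbb C^*/\mathbb C^*$, with $s\ge1$, for each $D_{A,j}\in T$.

Here $\mathrm{Aff}$ is the affine group of the line.

Put $\gamma_A=\sum_{r\in A}\gamma_r$. Since $c(\gamma_r)=0$, we have $\sum_{r<s\in A}(\gamma_r,\gamma_s)=c(\gamma_A)$. Since $c_j(\delta_j)=0$, we have $c(\gamma_A)+(\gamma_A,\delta_j-\Lambda_j)=c_j(\delta_j+\gamma_A)$. Therefore
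$$\operatorname{ord}_{D_A}\phi=p\,c(\gamma_A),\qquad \operatorname{ord}_{D_{A,j}}\phi=p\,c_j(\delta_j+\gamma_A).\tag{4.4}$$
For $j=\infty$, use the change of coordinates in Lemma 3.1(2) together with $(\gamma_r,\gamma_r)=2(\rho,\gamma_r)$.

**Step 3: removal of the local system.** Call a component of $D$ *positive* if $\phi$ has positive order along it. Let $D'$ be the sum of the other components. The residues of $d+\frac1m d\log\phi$ on the trivial bundle lie in $(-1,1)$. Hence the logarithmic extension with residues in $(0,1]$ is $\mathcal O(-D')$.

By the Hodge theory of unitary local systems [EV, Ti], together with duality, this extension computes the graded pieces of compactly supported cohomology:
$$\operatorname{gr}_F^sH_c^{s+q}(\operatorname{Conf}_nC,\phi^*\mathcal K)=H^q\big(\overline C_n,\Omega^s(\log D)(-D')\big).$$

Filter $\mathcal O(-D')$ by the subsheaves $\sum_{|T|=l}\mathcal O(-D+\sum_{E\in T}E)$, where $T$ runs over sets of positive components. The successive quotients are $\bigoplus_{|T|=l}\mathcal O_{D_T}(-\partial D_T)$, where $\partial D_T=D_T\setminus D_T^\circ$. On $D_T$ we also have the residue sequence
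$$0\to\Omega^1_{D_T}(\log\partial D_T)\to\Omega^1(\log D)|_{D_T}\to\mathcal O_{D_T}\otimes\mathbb C^T\to0 .$$
Both constructions respect permutations, and $\bigwedge\mathbb C^T=H^*(\mathbb C^*)^{\otimes T}$. Moreover, $\Omega^s_{D_T}(\log\partial D_T)(-\partial D_T)$ computes $\operatorname{gr}^s_FH^*_c(D^\circ_T)$.

Taking equivariant Euler characteristics, we may therefore replace $H^*_c(\operatorname{Conf}_nC,\phi^*\mathcal K)$ in (4.3) by
$$\bigoplus_TH_c^*(D_T^\circ)\otimes H^*(\mathbb C^*)^{\otimes T}.\tag{4.5}$$
The sum is over nested sets of positive components, and the coefficients are now constant.

**Step 4: summation over trees.** We use Getzler's formula [Ge]. Let $V$ be a variety, and let $R$ be a graded space of labels with positive charges. Then
$$\sum_sh\big((H_c^*(\operatorname{Conf}_sV)\otimes R^{\otimes s})^{\mathfrak S_s}\big)=(1+h(R))^{[h(H_c^*V)]},$$
where $h$ also records a charge $\gamma$ by $e^{-\gamma}$. For $V=\mathbb C$, $\mathbb C^*$ and $C$, the exponents are $t$, $t-1$ and $t-k$. Passing to the quotient by a free action of $\mathrm{Aff}$ or $\mathbb C^*$ divides the relevant terms by $t(t-1)$ or $t-1$, respectively.

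Let $f-1$ be the total contribution, in (4.3) and (4.5), of everything that can be attached at one unmarked point. Such an object is either a single block, or a factor $\operatorname{Conf}_s\mathbb C/\mathrm{Aff}$ carrying $s\ge2$ objects of the same kind. In the second case its charge $\gamma$ must satisfy $c(\gamma)>0$, by (4.4), and it carries the factor $h(H^*(\mathbb C^*))=1-t$. Let $\Pi$ be the projection onto the terms with $c(\gamma)>0$. Then
$$f=u+\Pi\Big((1-t)\,\frac{f^{[t]}-1-t(f-1)}{t(t-1)}\Big)=u+\Pi\big(f-t^{-1}f^{[t]}\big).$$
As $\Pi u=0$, this is (4.1). So $f=\hat u$.

Let $f_j$ be the total contribution of everything attached at the $j$-th marked point. Such an object is either a stalk, counted by $u_j$, or a factor $\operatorname{Conf}_s\mathbb C^*/\mathbb C^*$. The latter carries $s\ge1$ objects counted by $f-1$, and one object counted by $f_j$. Let $\Pi_j$ be the projection onto the terms with $c_j(\gamma)>0$. Then
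$$f_j=u_j+\Pi_j\Big((1-t)\,\frac{f^{[t-1]}-1}{t-1}\,f_j\Big)=u_j+\Pi_j\big(f_j-f^{[t-1]}f_j\big).$$
As $\Pi_ju_j=0$, this is (4.2). So $f_j=\hat u_j$.

Finally, the configuration in $C$ contributes $f^{[t-k]}$. ∎

## 5. Proof of the positivity theorem

### 5.1. The Hodge types of the stalks

Proposition 3.2 gives $u=\Delta$ at $t=1$. To find the Hodge types, we compare each stalk with global cohomology. A similar local-to-global comparison underlies Sawin's work on multiple Dirichlet series [Saw].

**Proposition 5.1.** *We have $u=\hat u=\Delta$.*

*Proof.* If $u=\Delta$ to some depth, then $\Delta$ satisfies (4.1) to that depth, by Lemma 2.1(2). So $\hat u=\Delta$ to the same depth.

We show that $h(U_\gamma)=[e^{-\gamma}]\Delta$ by induction on $\gamma$. We have $U_0=\mathbb C$ and $U_{\alpha_i}=\mathbb C[1]$. By Proposition 3.2, it remains to treat $\gamma=\rho-w\rho$ with $\ell=\ell(w)\ge2$. In this case $h(U_\gamma)=(-1)^\ell t^s$ for some integer $s$. Put $d=(-1)^\ell(t^s-1)$. To depth $\gamma$, the induction hypothesis gives
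$$\hat u=\Delta+d\,e^{-\gamma},\qquad \hat u^{[t]}=\Delta_t+td\,e^{-\gamma}.$$

Apply Theorem 4.1 with $k=0$, and with $\gamma$ in place of $\beta$. Then $c_\infty(\delta)=c(\gamma-\delta)-c(\gamma)=c(\gamma-\delta)$. Every term $e^{-\delta}$ of $\hat u_\infty-1$ has $c_\infty(\delta)>0$. The complementary coefficient of $\hat u^{[t]}$ therefore vanishes, by (4.1). Hence
$$h(H_\gamma)=(-t)^\ell+td=(-1)^\ell\,(t^\ell+t^{s+1}-t).$$

On the other hand, $H_\gamma$ is dual to the invariant global cohomology of the Verdier dual of $\mathcal P(\Phi_\gamma)$. That sheaf is conic, so its global cohomology is its stalk at the origin. By Proposition 3.2, $H_\gamma$ is one-dimensional. Thus $t^\ell+t^{s+1}-t$ is a monomial. Since $\ell\ge2$, this forces $s=0$. ∎

**Corollary 5.2.** *Let $j\le k$ and $a=\Lambda_j+\rho$. Assume that $\Lambda_j$ is $J$-dominant, and that $c_j(\gamma)\ne0$ whenever $0\le\gamma\le\beta$ and $\gamma\notin Q_J^+$. Then $u_j=e^{-a}A_J(a)$.*

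*Proof.* By Lemma 3.1(1), only $\gamma\in Q^+_J$ contribute. Adjoin to $J$ a node $*$, with
$$(\alpha_*,\alpha_*)=2,\qquad(\alpha_*,\alpha_i)=-(\Lambda_j,\alpha_i)\quad(i\in J).$$
This defines a symmetrizable Kac–Moody algebra. Regard $z_j$ as a point of color $*$. Translation invariance then gives $U^j_\gamma[1]=U_{\alpha_*+\gamma}$.

By Proposition 5.1 for the new algebra, $-e^{-\alpha_*}u_j$ is the part of its Weyl denominator which has degree one in $e^{-\alpha_*}$. The root spaces of $\alpha_*$-degree $-1$ form the irreducible integrable $\mathfrak g_J$-module of highest weight $-\alpha_*$. This weight agrees with $\Lambda_j$ on the coroots in $J$. The Weyl–Kac formula for $\mathfrak g_J$ now gives the result. ∎

### 5.2. Proof of Theorem 2.8

Fix a $(J\cap J')$-dominant weight $\Omega$ with $\beta=\Lambda+\Lambda'-\Omega\in Q^+$. Put $a=\Lambda+\rho$, $a'=\Lambda'+\rho$ and $b=\Omega+\rho$. By (2.1),
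$$N_\Omega(t)=[e^{-\beta}]\;\frac{\Delta_t}{\Delta^2}\cdot e^{-a}X(A_J(a))\cdot e^{-a'}X(A_{J'}(a'))\cdot e^bY_b .\tag{5.1}$$

Take $k=2$, with $\Lambda_1=\Lambda+\eta$ and $\Lambda_2=\Lambda'+\eta'$. Here $(\eta,\alpha_i)=0$ for $i\in J$. For $i\notin J$, the number $(\eta,\alpha_i)$ is positive and very small, and is chosen so that $(\Lambda_1,\alpha_i)$ is rational. The weight $\eta'$ is chosen in the same way for $J'$. Let $0<\gamma\le\beta$.

*The finite marked points.* We have $c_1(\gamma)=c_a(\gamma)-(\eta,\gamma)$. This is positive exactly when $c_a(\gamma)>0$, and it can vanish only for $\gamma\in Q_J^+$. Since $\eta$ is fixed by $W_J$, Corollary 5.2 gives $u_1=e^{-a}A_J(a)$.

By Proposition 5.1, $\hat u^{[t-1]}=Z$. Thus (4.2) is the recursion of Lemma 2.3, and $\hat u_1=e^{-a}X(A_J(a))$. Likewise, $\hat u_2=e^{-a'}X(A_{J'}(a'))$.

*The point at infinity.* We have $c_\infty(\gamma)=c_{-b}(\gamma)+(\eta+\eta',\gamma)$. If $\gamma\notin Q^+_{J\cap J'}$, the second term is small and positive. If $\gamma\in Q^+_{J\cap J'}$, it vanishes. In that case Lemma 2.2, with $\lambda=\Lambda+\Lambda'$ and $\mu=\Omega$, gives
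$$c_{-b}(\gamma)=\tfrac12(\gamma,\gamma+\Omega)+\tfrac12(\gamma,\Omega)+(\gamma,\rho)>0 .$$
In both cases $c_\infty(\gamma)\neq0$, and $c_\infty(\gamma)>0$ exactly when $c_{-b}(\gamma)\ge0$. Thus (4.2) is the recursion defining $Y_b$, and $\hat u_\infty=e^bY_b$.

Since $\hat u^{[t-2]}=\Delta_t/\Delta^2$, Theorem 4.1 and (5.1) give $N_\Omega(t)=h(H_\beta)$. By Lemma 3.1(2), $H_\beta$ is concentrated in degree $0$. We conclude that
$$N_\Omega(t)=\sum_s\dim\operatorname{gr}_F^s\,H^0(\mathbb C^{S_\beta},\mathcal P)^{\Sigma_\beta}\;t^s ,$$
which has nonnegative coefficients. ∎

## 6. Consequences and perspectives

### 6.1. Levi branching and nonsymmetric Hall–Littlewood functions

Write $V_J(\Lambda)$ for the irreducible module of highest weight $\Lambda$ over the Levi subalgebra attached to $J$.

**Corollary 6.1.** *Let $\lambda$ be dominant, let $\Lambda$ be $J$-dominant, and let $a,a'$ be arbitrary weights.*

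1. *We have $\chi_\lambda M^J_\Lambda\in\sum_\Omega\mathbb N[t]\,M^J_\Omega$. At $t=1$, the coefficient of $M^J_\Omega$ is the multiplicity of $V_J(\Omega)$ in $V(\lambda)\otimes V_J(\Lambda)$. In particular, $\chi_\lambda E_a\in\sum_b\mathbb N[t]\,E_b$.*
2. *We have $e^{-\rho}E_aE_{a'}/\Delta_t\in\sum_b\mathbb N[t]\,E_b$.*
3. *All coefficients of the series $M^J_\Lambda$ lie in $\mathbb N[t]$.*

*Proof.* Parts (1) and (2) are special cases of Theorem 2.8, in view of Proposition 2.5. For (3), multiply by $M_{\Lambda'}$ with all $\langle\Lambda',\alpha_i^\vee\rangle\gg0$. By Example 2.7, the coefficient $N_{\Lambda+\Lambda'-\beta}(t)$ then equals $[e^{\Lambda-\beta}]M^J_\Lambda$. ∎

Part (1) is the Kac–Moody counterpart of the theorem of Grojnowski and Haiman.

**Example 6.2.** For $\mathfrak{sl}_3$, take $\Lambda=-\rho/3$ and write $x_i=e^{-\alpha_i}$. To depth $\alpha_1+\alpha_2$,
$$M_\Lambda=e^\Lambda(1+tx_1+tx_2+2t\,x_1x_2),$$
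$$M_\Lambda^2=M_{2\Lambda}+tM_{2\Lambda-\alpha_1}+tM_{2\Lambda-\alpha_2}+(t+t^2)M_{2\Lambda-\alpha_1-\alpha_2}.$$

### 6.2. Hall–Littlewood functions

The Hall–Littlewood functions $P_\mu$ of [Vi] are determined by the unitriangular relations $\chi_\lambda=\sum_\mu K_{\lambda,\mu}(t)P_\mu$. Thus $P_\nu$ is $W$-invariant and monic with top $\nu$. Moreover, $[e^\mu](P_\nu/Z)=\delta_{\mu,\nu}$ for dominant $\mu$.

**Lemma 6.3.** *We have $P_\nu=\sum_bf_bE_b$, summed over $b\le\nu$ with $|b|^2=|\nu|^2$, where each $f_b$ is zero or a power of $t$.*

*Proof.* Put $f=P_\nu/Z$. Suppose that $\langle b,\alpha_i^\vee\rangle=-n<0$. The series $(1-te^{-\alpha_i})f$ is $1-e^{-\alpha_i}$ times an $s_i$-invariant series. Its coefficients at $b$ and $s_ib-\alpha_i$ are therefore opposite. This gives
$$f_b=tf_{s_ib}\quad(n=1),\qquad f_b=tf_{s_ib}+tf_{b+\alpha_i}-f_{s_ib-\alpha_i}\quad(n\ge2).$$
For $n\ge2$, the weights $b+\alpha_i$ and $s_ib-\alpha_i$ have strictly smaller norm than $b$. Induction on $\nu-b$ now shows that $f_b=0$ if $|b|^2<|\nu|^2$, and that $f_b$ is zero or a power of $t$ if $|b|^2=|\nu|^2$.

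Every weight of $Zf=P_\nu$ is conjugate to a dominant $\mu\le\nu$, and $|\nu|^2-|\mu|^2=(\nu+\mu,\nu-\mu)\ge0$. By Lemma 2.3, $f=\sum_{|b|^2=|\nu|^2}f_bX(e^b)$. ∎

**Theorem 6.4.** *For all dominant $\lambda$ and $\nu$, we have*
$$\chi_\lambda P_\nu=\sum_\mu C^\mu_{\lambda,\nu}(t)\,P_\mu,\qquad C^\mu_{\lambda,\nu}(t)\in\mathbb N[t].$$
*The constant term $C^\mu_{\lambda,\nu}(0)$ is the multiplicity of $V(\mu)$ in $V(\lambda)\otimes V(\nu)$.*

*Proof.* By Lemma 6.3,
$$C^\mu_{\lambda,\nu}(t)=[e^\mu](\chi_\lambda P_\nu/Z)=\sum_bf_b\,[e^\mu]\big(\chi_\lambda X(e^b)\big).$$
Lemma 2.2 gives $(\gamma,\gamma+2\mu)\ge0$ for $0\le\gamma\le\lambda+\nu-\mu$. By Proposition 2.6, $[e^\mu](\chi_\lambda X(e^b))$ is therefore the coefficient of $M_{\mu-\rho}$ in $\chi_\lambda M_{b-\rho}$. It lies in $\mathbb N[t]$ by Corollary 6.1(1). At $t=0$ we have $P_\mu=\chi_\mu$. ∎

The Kostka–Foulkes polynomials are themselves structure constants.

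**Proposition 6.5.** *If $\mu$ is a dominant weight of $V(\lambda)$, then $K_{\lambda,\mu}(t)$ is the coefficient of $M_{\mu/2-\rho}$ in $\chi_\lambda M_{-\mu/2-\rho}$. It is therefore a Hodge polynomial with nonnegative coefficients.*

*Proof.* By [Kac, §11.2], $\lambda$ is not orthogonal to any component of the support of $\lambda-\mu$. Lemma 2.2 then gives $(\gamma,\gamma+\mu)>0$ for $0<\gamma\le\lambda-\mu$. Hence $X(e^{-\mu/2})=e^{-\mu/2}/Z$ to depth $\lambda-\mu$. By Proposition 2.6, the coefficient in question is $[e^\mu](\chi_\lambda/Z)$. ∎

**Example 6.6.** For $\widehat{\mathfrak{sl}}_2$ we have $K_{0,-\delta}(t)=t^2-t$, so the hypothesis of Proposition 6.5 is needed. Theorem 6.4 needs no such hypothesis. Here $P_0=1+(t-t^2)e^{-\delta}+\cdots$ and $\chi_{\Lambda_0}=P_{\Lambda_0}+t^2P_{\Lambda_0-\delta}+\cdots$. The negative term cancels in the product:
$$\chi_{\Lambda_0}P_0=P_{\Lambda_0}+tP_{\Lambda_0-\delta}+\cdots .$$

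### 6.3. The problem of a charge

It is natural to ask for a combinatorial statistic which computes $N_\Omega(t)$. We do not have one. The following observation shows what such a statistic would have to achieve.

**Proposition 6.7.** *Every Kronecker coefficient is a coefficient of some $N_\Omega(t)$.*

*Proof.* Take the diagram with a central node $0$ and three arms of length $n-1$. Let $J=J'=I\setminus\{0\}$. The root spaces of $\alpha_0$-degree $-1$ form the module $\mathbb C^n\otimes\mathbb C^n\otimes\mathbb C^n$ over $\mathfrak{sl}_n^{\oplus3}$. Let $\Delta'_t$ be the product of the factors of $\Delta_t$ whose roots involve $\alpha_0$.

If $\langle\Omega,\alpha_0^\vee\rangle\ll0$, then $M^J_\Omega=\operatorname{ch}V_J(\Omega)/\Delta_t'$ to any fixed depth. Indeed, $c_{\Omega+\rho}$ is then positive on the relevant $\gamma\notin Q_J^+$. This gives the first condition of Lemma 2.3, and the second is Lemma 2.1(1) for the Levi subalgebra.

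Now take $\Lambda=\Lambda'=-s\omega_0$, where $\omega_0$ is the fundamental weight and $s\gg0$. To any fixed depth, the expansion in Theorem 2.8 becomes
$$e^{2\Lambda}/\Delta'_t=\sum_\Omega N_\Omega(t)\operatorname{ch}V_J(\Omega).$$
On the left, the part of degree $d$ in both $t$ and $e^{-\alpha_0}$ is the character of $\operatorname{Sym}^d(\mathbb C^n\otimes\mathbb C^n\otimes\mathbb C^n)$. Its multiplicities are the Kronecker coefficients for partitions of $d$ with at most $n$ parts. ∎

These diagrams are of indefinite type for $n\ge4$. In finite and affine type this obstruction is absent, and one may still hope for a statistic on crystals which realizes Theorem 2.8 in the spirit of [LL].
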